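\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ntt}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmq}[thm]{Remark}
\newtheorem{exm}[thm]{Example}

\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\CH}{CH}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Af}{\mathbf{A}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathrm{V}}
\newcommand{\El}{\mathrm{El}}

\begin{document}

\title{Arithmetic curves and set-theoretic complete intersections}
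\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\section{Introduction}

Let $R$ be the ring of $S$-integers of a number field, for a finite set of
places $S$, and let $\Af^n_R$ be affine $n$-space over $R$. This scheme has
dimension $n+1$. Given a closed subset $V$ of $\Af^n_R$, we ask how many
polynomials are needed to define it as a set. By a {\em curve} we mean a closed
subset all of whose irreducible components have dimension one. A curve in an
integral affine scheme of dimension $d$ is a {\em set-theoretic complete
intersection} if it is the zero set of $d-1$ functions.

Over a field, the question goes back to Kronecker. Storch \cite{storch} and
Eisenbud and Evans \cite{ee} proved that the dimension of the ambient affine
space is always enough. The theorem of \cite{ee} applies to $\Af^n_R$, where it
gives $n+1$ equations. The problem is then to save one equation. For curves in
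affine space over a field which are local complete intersections, this was done
by Ferrand \cite{fer} and Szpiro \cite{szp} in dimension three, and by Mohan
Kumar \cite{mk} in any dimension. In characteristic $p$, Cowsik and Nori
\cite{cn} removed every hypothesis on the singularities of the curve, and
Lyubeznik \cite{lyu} went on to treat all algebraic sets without isolated
points. The argument of Cowsik and Nori rests on the Frobenius map.

Our aim is to solve the same problem over $R$. Here a curve is a union of
curves over finite fields and of spectra of orders in number fields (possibly
localized), with arbitrary singularities. As far as we know, no earlier result
covers all such curves, even in $\Af^2_{\Z}$.

There is no Frobenius map in this setting. We use instead the fact that the
local class groups of a normal arithmetic surface are torsion (paragraph
\ref{torsion}). A Bertini theorem over $\Z$ (paragraph \ref{sections}) and
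Grothendieck's connectedness theorem (paragraph \ref{residual}) reduce the
problem, near $V$, to such a surface. A construction of Boraty\'nski \cite{bor}
then gives the following statement (see paragraph \ref{affspace}).

\begin{thm}
\label{intro1}
Let $n\geq 1$. A closed subset of $\Af^n_R$ is the zero set of $n$ polynomials
if and only if it has no isolated point. In particular, every curve in
$\Af^n_{\Z}$ is a set-theoretic complete intersection.
\end{thm}

\begin{rmq}
In algebraic terms, an ideal of $\Z[x_1,\dots,x_n]$ is generated up to radical
by $n$ elements exactly when none of its minimal primes is maximal. The same
holds on every normal affine toric scheme of relative dimension $n\geq 2$ over
$\Z$ (Remark \ref{toric}).
\end{rmq}

Our second aim is to replace affine space by an arbitrary smooth affine scheme.
Projective modules need no longer be free, and there is an obstruction in the
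Chow group $\CH_1$ of one-cycles. For points on a smooth affine variety over an
algebraically closed field, Murthy \cite{mur} showed that the class in $\CH_0$
is the only obstruction to being a complete intersection. We prove a
set-theoretic counterpart for arithmetic curves (paragraph \ref{smoothcase}).

\begin{thm}
\label{intro2}
Let $X$ be a connected affine scheme of dimension $d\geq 2$, smooth over $R$ or
over a finite field.
\begin{enumerate}
\item A curve in $X$, with irreducible components $C_i$, is a set-theoretic
complete intersection if and only if $\sum n_iC_i=0$ in $\CH_1(X)$ for some
integers $n_i>0$.
\item The following conditions are equivalent:
\begin{enumerate}
\item the group $\CH_1(X)$ is torsion;
\item every curve in $X$ is a set-theoretic complete intersection;
\item every closed subset of $X$ without isolated points is the zero set of
$d-1$ functions.
\end{enumerate}
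\end{enumerate}
\end{thm}

\begin{rmq}
The conditions in (2) hold for every affine open subscheme of $\Af^n_R$, for
instance for split tori and for $\mathbf{GL}_m$ (Corollary \ref{cyl}). They can
fail for $d=2$, as one sees on a punctured elliptic curve of positive rank. We
do not decide whether $\CH_1(X)$ is torsion for every $X$ of dimension
$d\geq 3$.
\end{rmq}


\section{Equations near a closed subset}

The following conventions apply to the whole paper. An {\em arithmetic ring} is
a finitely generated $\Z$-algebra, and an {\em arithmetic scheme} is the
spectrum of such a ring. Dimension always means Krull dimension, also in the
grading of Chow groups. Schemes of finite type over $\Z$ are excellent, and
their closed points have finite residue fields. If such a scheme is integral of
dimension $d$, then its non-empty open subsets and its local rings at closed
points have dimension $d$.

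For a tuple of functions $f$, we write $\V(f)$ for its zero locus. A closed
subset carries its reduced structure unless we say otherwise. We write $\El_r$
for the group generated by the elementary matrices of size $r$. It contains
$\diag(u,u^{-1},1,\dots,1)$ for every unit $u$.

\subsection{Torsion in dimensions one and two}
\label{torsion}
The two lemmas of this paragraph are well known. They belong to the circle of
ideas used by Moret-Bailly \cite{mb} for Skolem problems, and by Gabber, Liu and
Lorenzini \cite{gll} for moving lemmas.

\begin{lem}
\label{dimone}
Let $B$ be a reduced arithmetic ring of dimension $\leq 1$. Then $\pic(B)$ and
$SK_1(B)$ are torsion. Moreover, $\CH_0(X)$ is torsion for every integral
arithmetic scheme $X$ of positive dimension.
\end{lem}

\begin{proof}
The normalization $B'$ of $B$ is a finite product of finite fields and of rings
of $S$-integers of global fields, so $\pic(B')$ is finite. The kernel of
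$\pic(B)\to\pic(B')$ is a quotient of $(B'/\mathfrak c)^\times$, where
$\mathfrak c$ is the conductor, and this group is finite.

The group $SK_1(B)$ is generated by the Mennicke symbols $[a,b]$ of unimodular
pairs. Such a symbol is multiplicative in $b$, and does not change when we add
to one entry a multiple of the other (\cite{bass}, chap.~VI). By prime avoidance
we may suppose that $a$ lies in no minimal prime. Then $B/a$ is finite, so
$b^N\equiv 1 \pmod a$ for some $N\geq1$, and $[a,b]^N=[a,1]=1$.

Finally, a closed point of $X$ lies on an integral curve. A point above it on
the normalization of this curve has a principal multiple, and we push this
relation forward to $X$.
\end{proof}

\begin{lem}
\label{dimtwo}
Let $W$ be a normal arithmetic scheme of pure dimension $2$, and let $\Delta$ be
an effective Weil divisor on $W$, with support $D$. There are an integer
$m\geq 1$ and a function $g\in\Oc(W)$ whose divisor is $m\Delta$ in a
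neighbourhood of $D$.
\end{lem}

\begin{proof}
An excellent normal local ring of dimension $2$ with finite residue field has
torsion class group (see \cite{goh} and \cite{mb}, \S 2). As $W$ has only
finitely many singular points, a multiple of $\Delta$ is defined by an
invertible ideal $\mathfrak d$. By Lemma \ref{dimone}, we may replace
$\mathfrak d$ by a power so that $\mathfrak d\otimes\Oc(D)$ is free. Lift a basis
to $g\in\mathfrak d$. By Nakayama's lemma, $g$ generates $\mathfrak d$ near $D$.
\end{proof}

\subsection{Hypersurface sections over $\Z$}
\label{sections}
We only need sections which are regular in codimension one. They can be obtained
from two sieve results.

The first is due to Poonen (\cite{poo}, Theorem 3.2). Let $Z$ be a smooth
locally closed subscheme of a projective space over $\F_p$. Then the homogeneous
forms whose $1$-jet on $Z$ vanishes along a subset of positive dimension have
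density zero.

The second is due to Ekedahl (\cite{eke}; see also \cite{ps}, Lemmas 20 and 21).
Let $B\subset\Af^N_{\Z}$ be closed, with $B_{\Q}$ of codimension $\geq 2$. For
each prime $p$, let $\Omega_p$ be a non-empty subset of $\F_p^N$, which contains
the complement of $B(\F_p)$ for all but finitely many $p$. Then the points of
$\Z^N$ which reduce into $\Omega_p$ for every $p$ have positive lower density.
In particular they are Zariski dense.

\begin{prop}
\label{bertini}
Let $A$ be an arithmetic ring, $I$ an ideal of $A$, and
$U=\spec A\setminus\V(I)$. Let $Y$ be a closed subscheme of $U$ of pure
dimension $e\geq 3$, with $\dim\sing Y\leq e-2$. Then there is $f\in I$ such
that the scheme $Y\cap\V(f)$ is empty or of pure dimension $e-1$, and its
singular locus has dimension $\leq e-3$.
\end{prop}

\begin{proof}
By generic smoothness, we can partition $Y$ into finitely many integral locally
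closed subschemes $Z$, each smooth over $\Z$ or over some $\F_p$, so that
$\sing Y$ is a union of strata. For $f\in I$, let $\Sigma(f)$ be the union, over
the strata, of the sets of points of $Z$ at which $f$ and its relative
differential both vanish. We say that $f$ is {\em good at $p$} if the fibre of
$\Sigma(f)$ above $p$ is finite. This depends only on $f$ modulo $p$.

It is enough to find an $f$ which is good at every $p$, and for which
$\Sigma(f)$ has empty generic fibre. Indeed, the constructible set $\Sigma(f)$
then lies above finitely many primes, so it is a finite set of closed points.
Hence $f$ vanishes identically on no stratum of positive dimension. Therefore
$Y\cap\V(f)$ has pure dimension $e-1$ if it is not empty, and
$\sing Y\cap\V(f)$ has dimension $\leq e-3$. At a closed point $y$ of
$Y\cap\V(f)$ outside $\sing Y\cup\Sigma(f)$, we have
$f\notin\mathfrak m_{Y,y}^2$, so that $Y\cap\V(f)$ is regular at $y$.

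Let the $h_i$ generate $I$, and let $x_0=1,x_1,\dots,x_l$ generate the ring $A$.
Consider a finite family $\Lambda=(\lambda_1,\dots,\lambda_N)$ in $I$ which
contains the products of the $h_i$ by all monomials of degree $\leq 3$ in the
$x_k$. We view $\Af^N$ as the space of linear combinations of the $\lambda_j$.
Over $\overline{\Q}$, these combinations take arbitrary $1$-jets at any two
distinct points of $U$. The vanishing of the $1$-jet at a point of a stratum
$Z$ amounts to $\dim Z_{\Q}+1$ linear conditions. So, in $\Af^N_{\Q}$, the
combinations $f$ for which $\Sigma(f)$ has a geometric point lie in a proper
closed subset. Those for which it has two lie in a closed subset of codimension
$\geq 2$. Let $B$ be the closure of the latter in $\Af^N_{\Z}$. By Chevalley's
theorem, the existence of two geometric points is a constructible condition on
$\Af^N_{\Z}$. Hence, for all but finitely many $p$, every element of
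$\F_p^N\setminus B(\F_p)$ is good at $p$, and this set is not empty.

Let $p$ be one of the remaining primes. The functions $h_ix_k$ define an
immersion of $U_{\F_p}$ in a projective space, and a form of positive degree in
them is the reduction of an element of $I$. By Poonen's theorem, applied to the
fibres of the strata, some element of $I$ is good at $p$. We add one such element
to $\Lambda$ for each of these primes.

For the enlarged family, the set $\Omega_p\subset\F_p^N$ of good combinations is
non-empty for every $p$, and the dimension count above still applies. Ekedahl's
theorem gives a Zariski dense set of integral combinations which are good at
every $p$. One of them has $\Sigma(f)$ with empty generic fibre.
\end{proof}

\subsection{The residual surface}
\label{residual}

\begin{ntt}
Let $X=\spec A$, and fix $r\geq1$. A {\em system} of length $r$ on $X$ is a pair
$(f,V)$, where $f\in A^r$ and $V$ is an open and closed subset of $\V(f)$. Thus
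$f$ defines $V$ in a neighbourhood of $V$.

Suppose that $X$ is a regular integral arithmetic scheme of dimension $r+1$, and
that $V$ is a curve with components $C_i$. Then $f$ is a regular sequence along
$V$, and we put
$$\cyc(f,V)=\sum_i \operatorname{length}\big(\Oc_{X,C_i}/(f)\big)\,C_i\,.$$
\end{ntt}

We shall use Grothendieck's connectedness theorem (\cite{sga2}, expos\'e XIII,
2.1) in the following form. If $\Oc$ is a complete local domain of dimension $d$,
and $f_1,\dots,f_{d-2}$ lie in its maximal ideal, then the punctured spectrum of
$\Oc/(f_1,\dots,f_{d-2})$ is connected.

\begin{thm}
\label{local}
Let $X=\spec A$ be a normal integral arithmetic scheme of dimension $d\geq 2$,
and let $V$ be a closed subset without isolated points. Then there is a system
$(f,V)$ of length $d-1$.

Suppose moreover that $X$ is regular and that $V$ is a curve, and let
$z=\sum n_iC_i$ be a cycle with support $V$ and with all $n_i>0$. Then we can
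arrange that $\cyc(f,V)$ is a positive multiple of $z$.
\end{thm}

\begin{proof}
We may suppose that $V$ is neither empty nor equal to $X$. Let $I$ be its ideal.
As $X$ is normal, we can apply Proposition \ref{bertini} $d-2$ times, starting
from $X\setminus V$. We obtain $f_1,\dots,f_{d-2}\in I$ such that the scheme
$$Y=\V(f_1,\dots,f_{d-2})\setminus V$$
is empty or of pure dimension $2$, and is regular outside a finite set $\Sigma$
of closed points. If $Y$ is empty, we take $f_{d-1}=0$. Otherwise, let $W$ be
the reduced closure of $Y$ in $X$, let $\nu:W'\to W$ be its normalization, and
put $D=\nu^{-1}(V)$. We have $\dim D\leq 1$.

We claim that $D$ has no isolated point. Suppose that $w$ is one, and put
$x=\nu(w)$ and $T=\spec\widehat{\Oc}_{X,x}$. By excellence, $T$ is normal, hence
integral. We have
$$W'\times_XT=\coprod_{\nu(w')=x}\spec\widehat{\Oc}_{W',w'}\,.$$
Let $B\subset T$ be the image of the term indexed by $w$. It is closed, of
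dimension $2$, and meets $V_T$ only at $x$. No point of $T$ maps to $\Sigma$, so
$W'_T\to W_T$ is an isomorphism above $T\setminus V_T$. Therefore $B$ also meets
the images of the other terms only at $x$. It follows that $B\setminus\{x\}$ is
a non-empty open and closed subset of
$$(V_T\cup W_T)\setminus\{x\}=\V(f_1,\dots,f_{d-2})_T\setminus\{x\}\,.$$
Its complement contains $V_T\setminus\{x\}$, which is not empty because $x$ is
not isolated in $V$. This contradicts the connectedness theorem, and the claim
follows.

So $D$ is the support of an effective Weil divisor $\Delta$ on $W'$, possibly
zero. Let $g$ be given by Lemma \ref{dimtwo}. Then $\V(g)=D\sqcup D'$ with $D'$
closed. Choose $c\in A$ equal to $1$ on $V$ and to $0$ on $\Sigma$, and let
$\mathfrak c$ be the conductor of $\Oc(W')$ in $\Oc(W)$. The ideal $I\mathfrak c$
of $\Oc(W')$ is contained in $I\Oc(W)$. Its zero set lies in
$\nu^{-1}(V\cup\Sigma)$, on which $cg$ vanishes. Hence some power $(cg)^N$ is the
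image of an element $f_{d-1}\in I$. We get
$$\V(f_1,\dots,f_{d-1})=V\cup\nu(D')\cup\big(W\cap\V(c)\big)\,.$$
The last two sets are closed and disjoint from $V$. This proves the first
assertion.

Now let $X$ be regular and let $V$ be a curve. The scheme
$\V(f_1,\dots,f_{d-2})$ has dimension $\leq 2$, so it is Cohen--Macaulay of pure
dimension $2$. In particular $Y$ is dense in it. It is generically reduced, hence
reduced, and so it equals $W$. Thus every component of $V$ is the image of a
component of $D$, and we can choose the coefficients of $\Delta$ so that
$\nu_*\Delta$ is a multiple of $z$. The order of a function along a curve of $W$
can be computed on the normalization (\cite{ful}, Example 1.2.3), whence
$\cyc(f,V)=Nm\,\nu_*\Delta$.
\end{proof}


\section{Systems of equations and associated bundles}

We recall Boraty\'nski's construction \cite{bor}, in the universal form due to
Mohan Kumar and Nori (see \cite{swan} and \cite{mur}, \S 2). We then deform
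systems along the affine line. This point of view comes from the theory of Euler
class groups (see \cite{bs} and \cite{af}), and we prove the few facts that we
need. From now on, all systems have a fixed length $r\geq 2$.

\subsection{The bundle of a system}
\label{bundle}
For $N\geq 1$ we put
$$f^{(N)}=(f_1^N,f_2,\dots,f_r)\,.$$
If $(f,V)$ is a system, then so is $(f^{(N)},V)$. Consider the smooth
$\Z$-scheme
$$Q=\spec\Z[x_1,\dots,x_r,y_1,\dots,y_r,s]\big/
\big(\textstyle\sum x_iy_i-s(1-s)\big)$$
and its closed subscheme $Z=\V(x,s)\simeq\Af^r_{\Z}$.

Let $(f,V)$ be a system on $X=\spec A$. There is a unique idempotent of $A/(f)$
which is $0$ on $V$ and $1$ on the rest of $\V(f)$. Lift it to $s\in A$, and
write $s(1-s)=\sum f_ig_i$. We obtain a morphism $q=(f,g,s):X\to Q$ with
$q^{-1}(Z)=V$ as sets. We say that $q$ {\em represents} the system.

On the open subset $D(s(1-s))$ of $Q$, the vector $x$ is unimodular. By Suslin's
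theorem \cite{sus}, the vector $x^{((r-1)!)}$ is then the first column of a
matrix of determinant $1$. We use this matrix to glue the trivial bundles of rank
$r$ on $D(s)$ and on $D(1-s)$. The result is a vector bundle $\E$ on $Q$ with
trivial determinant. It has a section which is $(1,0,\dots,0)$ on $D(s)$ and
$x^{((r-1)!)}$ on $D(1-s)$. The zero set of this section is $Z$.

Hence $q^*\E$ has a section $\sigma$ with zero set $V$. It also has a basis near
$V$, which we call {\em canonical}, in which $\sigma=f^{((r-1)!)}$. Theorem
\ref{local} now gives:

\begin{thm}
\label{normal}
Let $X$ be a normal integral arithmetic scheme of dimension $d\geq 3$. Every
closed subset of $X$ without isolated points is the zero set of a section of a
vector bundle of rank $d-1$ with trivial determinant.
\end{thm}

\subsection{Homotopies and their properties}
\label{homotopy}
In the rest of this section and in the next one, $X=\spec A$ is connected, smooth
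over $R$ or over a finite field, and of dimension $d=r+1$. We use the theorem of
Lindel \cite{lin} and Popescu \cite{pop}: if $A$ is smooth over a perfect field,
or over a Dedekind ring with perfect residue fields, then every finitely
generated projective $A[t]$-module is extended from $A$ (see also \cite{ahw},
\S 5.2).

Two systems on $X$ are {\em homotopic} if they are the restrictions at $t=0$ and
$t=1$ of a system on $X\times\Af^1$, or are joined by a chain of such pairs. The
operation $f\mapsto f^{(N)}$ preserves this relation.

\begin{lem}
\label{invariance}
The isomorphism class $\E(f,V)$ of $q^*\E$ depends only on the homotopy class of
the system $(f,V)$ represented by $q$. It is trivial if $V=\emptyset$, and also
if $V=\V(f)$.
\end{lem}

\begin{proof}
Let $(f,g,s)$ and $(f,g',s')$ represent the same system. Then $s\equiv s'$ modulo
$(f)$. So $s_t=s+t(s'-s)$ satisfies $s_t(1-s_t)=\sum f_iG_i(t)$ for some
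$G\in A[t]^r$. After replacing $G$ by $G+(1-t)(g-G(0))+t(g'-G(1))$, we have a
morphism $X\times\Af^1\to Q$ joining the two given ones. By the theorem of Lindel
and Popescu, $q^*\E$ depends only on the system. The same theorem, applied to a
morphism representing a system on $X\times\Af^1$, gives the invariance under
homotopy. In the two special cases we can take $s=1$, respectively $s=0$, and
then $q$ factors through an open subset on which $\E$ is trivial.
\end{proof}

\begin{lem}
\label{elementary}
Let $(f,V)$ and $(f',V)$ be systems. Suppose that $f'=Mf$ in a neighbourhood of
$V$, for a matrix $M$ whose restriction to $V$ lies in $\El_r(\Oc(V))$. Then the
two systems are homotopic.
\end{lem}

\begin{proof}
We may take the neighbourhood to be $D(c)$, with $c=1$ on $V$. For large $k$ we
have $c^kf'=(c^kM)f$, where the matrix $c^kM$ has entries in $A$. As the scalar
matrix $c^k$ is the identity on $V$, it is enough to treat the case where $M$ has
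entries in $A$. Choose $\varepsilon(t)\in\El_r(A[t])$ with $\varepsilon(0)=1$ and
with $\varepsilon(1)=M$ on $V$. The matrix
$M(t)=\varepsilon(t)+t(M-\varepsilon(1))$ is invertible along $V\times\Af^1$. So
$(M(t)f,V\times\Af^1)$ is a system, and it joins the two given ones.
\end{proof}

The next lemma says that a unit factor can be removed once one of the equations
has been squared.

\begin{lem}
\label{unit}
Let $(f,V)$ be a system, and let $u\in A$ be invertible on $V$. Then
$\big((f_1^2,uf_2,f_3,\dots,f_r),V\big)$ is homotopic to $(f^{(2)},V)$.
\end{lem}

\begin{proof}
Let $v\in A$ be inverse to $u$ on $V$, and put
$f'=(uf_1,uv^2f_2,f_3,\dots,f_r)$. By Lemma \ref{elementary}, $(f',V)$ is
homotopic to $(f,V)$, so $(f'^{(2)},V)$ is homotopic to $(f^{(2)},V)$. On the
other hand, $f'^{(2)}$ is the image of $(f_1^2,uf_2,f_3,\dots,f_r)$ under
$\diag(u^2,v^2,1,\dots,1)$, and the same lemma applies again.
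\end{proof}

We need the general position lemma of Eisenbud and Evans (see \cite{bs},
Corollary 2.13). Let $B$ be a noetherian ring, $P$ a projective module of rank
$r$, $v\in P$ and $b\in B$. Then there is $w\in P$ such that the zero locus of
$v+bw$ has codimension $\geq r$ in $\spec B[1/b]$.

\begin{lem}
\label{moving}
Every system $(f,V)$ on $X$ is homotopic to a system $(f',C)$ in which $C$ is a
curve, possibly empty.
\end{lem}

\begin{proof}
Let $(f,g,s)$ represent the system, let $J=(f,1-s)$, and let
$V'=\V(J)=\V(f)\setminus V$. Since $1-s=(1-s)^2+s(1-s)$, the $f_i$ generate
$J/J^2$. For $w\in A^r$, put $F=f+t(1-s)^2w$. The $F_i$ generate $J[t]/J[t]^2$,
so $V'\times\Af^1$ is open and closed in $\V(F)$. Let $T$ be its complement. Then
$(F,T)$ is a system which restricts to $(f,V)$ at $t=0$. A point of $\V(F)$ at
which $s=1$ belongs to $V'\times\Af^1$, so $1-s$ is invertible on $T$. By general
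position, we can choose $w$ so that the fibre $C$ of $T$ at $t=1$ has codimension
$\geq r$ in $X$. By Krull's theorem, its components have codimension exactly $r$.
\end{proof}


\section{Trivialization by powers}

We show that a system whose cycle is torsion has a power with trivial bundle. The
main outside result is Vaserstein's theorem (\cite{vs}, Corollary 18.1.2). If $B$
is an arithmetic ring of dimension $\leq e$, with $e\geq 2$, then $\El_m(B)$ is
transitive on unimodular rows of length $m$ for all $m\geq e+1$. In particular,
stably free $B$-modules of rank $\geq e$ are free. We apply it to rings obtained
by doubling along an ideal, which is the usual way to get relative statements.

\begin{lem}
\label{relative}
Let $B$ be an arithmetic ring of dimension $\leq 2$, let $\overline B$ be a
quotient of $B$, and let $a$ be a unimodular row of length $m\geq 3$ over $B$. Let
$\overline\varepsilon\in\El_m(\overline B)$ satisfy
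$a\overline\varepsilon=(1,0,\dots,0)$ over $\overline B$. Then
$\overline\varepsilon$ lifts to a matrix $\gamma\in\mathbf{GL}_m(B)$ with
$a\gamma=(1,0,\dots,0)$.
\end{lem}

\begin{proof}
Put $\mathbf e=(1,0,\dots,0)$, and lift $\overline\varepsilon$ to
$\varepsilon\in\El_m(B)$. The ring $B\times_{\overline B}B$ is finite over $B$, so
it is arithmetic of dimension $\leq 2$. The pair $(a\varepsilon,\mathbf e)$ is a
unimodular row over it. Vaserstein's theorem gives invertible matrices
$\gamma_1,\gamma_2$ over $B$, equal over $\overline B$, with
$a\varepsilon\gamma_1=\mathbf e$ and $\mathbf e\gamma_2=\mathbf e$. We take
$\gamma=\varepsilon\gamma_1\gamma_2^{-1}$.
\end{proof}

\begin{lem}
\label{stable}
Let $(f,C)$ be a system on $X$, where $C$ is a curve and $\cyc(f,C)$ is torsion
in $\CH_1(X)$. Then, for some $N\geq 1$ and some morphism $q_N$ representing
$(f^{(N)},C)$, there is an isomorphism
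$$\Oc_X\oplus q_N^*\E\simeq\Oc_X^{r+1}$$
which, on $C$, sends the basis formed by $1$ and the canonical basis to the
standard basis.
\end{lem}

\begin{proof}
We first work on $Q$. Put $Q_0=Q$, and let $Q_i$ be the subscheme
$\V(x_1,\dots,x_i)$. Each $Q_{i-1}\setminus Q_i$ is the product of
$\mathbf G_{\rm m}$ by an affine space over $\Z$, and $Q_r$ is the disjoint union
of $Z$ and of another affine space. The Koszul complex shows that
$[\Oc_{Q_i}]=0$ in $K_0(Q)$ for $i\geq 1$. By localization, $K_0(Q)$ is generated
by $1$ and $[\Oc_Z]$. So
\begin{equation}
\label{kclass}
[\E]-r=\kappa\,[\Oc_Z]\quad\text{for some }\kappa\in\Z\,.
\end{equation}
Let $\theta_N:Q\to Q$ represent the system $(x^{(N)},Z)$. As $x^{(N)}$ is a
regular sequence along $Z$, the class $\theta_N^*[\Oc_Z]$ is that of the part of
the scheme $\V(x^{(N)})$ supported on $Z$. Filtering by the powers of $x_1$, we
find $\theta_N^*[\Oc_Z]=N[\Oc_Z]$.

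Let $\widetilde Q$ be the scheme obtained by gluing two copies of $Q$ along $Z$.
Using the canonical basis, we glue $\E$ on the first copy to the trivial bundle
on the second. This gives a bundle $\widetilde\E$ with trivial determinant. Put
$\xi=[\widetilde\E]-r$. The map $K_1(Q)\to K_1(Z)=K_1(\Z)$ is onto, so
$K_0(\widetilde Q)\to K_0(Q)^2$ is injective, by Milnor's Mayer--Vietoris sequence
(\cite{mil}, \S\S 2--3). The morphism $\theta_N$ preserves $Z$, hence acts on
$\widetilde Q$, and we deduce from (\ref{kclass}) that
\begin{equation}
\label{mult}
\theta_N^*\xi=N\xi\,.
\end{equation}

Now let $q$ represent $(f,C)$, and let $\widetilde X$ be the double of $X$ along
$C$. Then $q$ induces $\tilde q:\widetilde X\to\widetilde Q$. We claim that
$\tilde q^*\xi$ is torsion. Let $F_0\subset K_0(X)$ be the subgroup generated by
the classes of closed points. It is torsion by Lemma \ref{dimone}. Since $f$ is a
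regular sequence along $C$, the class $q^*[\Oc_Z]$ is that of the part of the
scheme $\V(f)$ supported on $C$. Modulo $F_0$, it is the image of $\cyc(f,C)$
under the natural map $\CH_1(X)\to K_0(X)/F_0$. So it is torsion, and by
(\ref{kclass}) the image of $\tilde q^*\xi$ in $K_0(X)^2$ is torsion. Consider the
exact sequence
$$\Oc(C)^\times\times SK_1(\Oc(C))\overset{\partial}{\longrightarrow}
K_0(\widetilde X)\longrightarrow K_0(X)^2\,.$$
A positive multiple of $\tilde q^*\xi$ is of the form $\partial(u,\mu)$. Its
determinant is the line bundle $L$ obtained by gluing with $u$, and
$\partial(u,1)=[L]-1$. This determinant is trivial, and $\mu$ is torsion by Lemma
\ref{dimone}. The claim follows.

Let $N$ kill $\tilde q^*\xi$. The morphism $q_N=\theta_N\circ q$ represents
$(f^{(N)},C)$, and $\tilde q_N^*\widetilde\E$ is stably free by (\ref{mult}). As
$\widetilde X$ is an arithmetic scheme of dimension $r+1$, Vaserstein's theorem
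shows that $\Oc\oplus\tilde q_N^*\widetilde\E$ is free. A trivialization consists
of an isomorphism $\phi_1:\Oc_X\oplus q_N^*\E\to\Oc_X^{r+1}$ and an automorphism
$\phi_2$ of $\Oc_X^{r+1}$, which agree on $C$ through the canonical basis. The
required isomorphism is $\phi_2^{-1}\phi_1$.
\end{proof}

\begin{thm}
\label{power}
Let $(f,C)$ be a system on $X$, where $C$ is a curve and $\cyc(f,C)$ is torsion
in $\CH_1(X)$. Then $\E(f^{(M)},C)$ is trivial for some $M\geq 1$.
\end{thm}

\begin{proof}
Take $N$ and $q_N$ as in Lemma \ref{stable}, and put $N'=N\,(r-1)!$ and
$P=q_N^*\E$. The bundle $P$ has a section $\sigma$ with zero set $C$, equal to
$f^{(N')}$ in the canonical basis. The lemma identifies $P$ with the kernel of a
unimodular row $a=(a_0,\dots,a_r)$ which equals $(1,0,\dots,0)$ on $C$.

Adding suitable multiples of $a_0$ to the other entries, we arrange by general
position that $\V(a_1,\dots,a_r)$ has dimension $\leq 1$. This is an elementary
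change of coordinates in $\Oc_X^{r+1}$. After it, there is a matrix
$\varepsilon_0\in\El_{r+1}(\Oc(C))$ with $a\varepsilon_0=(1,0,\dots,0)$, whose last
$r$ columns form the canonical basis of $P|_C$.

We now use the section which classically computes the Euler class of a
unimodular row, namely
$$\tau=\begin{cases}
(a_1,-a_0,a_3,-a_2,\dots,a_r,-a_{r-1})&\text{if $r$ is odd,}\\
(0,a_2,-a_1,a_4,-a_3,\dots,a_r,-a_{r-1})&\text{if $r$ is even.}
\end{cases}$$
Let $Y$ be its zero set. It is empty if $r$ is odd, and equal to
$\V(a_1,\dots,a_r)$ if $r$ is even. On $Y$ we have $a=(a_0,0,\dots,0)$, and the
matrix $\varepsilon_1=\diag(a_0^{-1},1,a_0,1,\dots,1)$ of $\El_{r+1}(\Oc(Y))$
satisfies $a\varepsilon_1=(1,0,\dots,0)$.

By general position, there is a section $\rho$ of $P[t]$ such that the zero set
$T\subset X\times\Af^1$ of
$$\sigma_t=(1-t)\sigma+t\tau+t(1-t)\rho$$
has codimension $\geq r$ wherever $t(1-t)\neq 0$. The fibres of $T$ at $t=0$ and
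$t=1$ are $C$ and $Y$. Hence $\dim T\leq 2$. Apply Lemma \ref{relative} to
$B=\Oc(T)$, to its quotient $\Oc(C)\times\Oc(Y)$, and to
$(\varepsilon_0,\varepsilon_1)$. The last $r$ columns of $\gamma$ form a basis of
$P[t]$ on $T$. We lift them to sections of $P[t]$. These form a basis on some open
set $D(c)$ with $c=1$ on $T$. The coordinates of $\sigma_t$ in this basis,
multiplied by a power of $c$, give a system $(F,T)$ on $X\times\Af^1$.

At $t=0$, our basis agrees on $C$ with the canonical one. By Lemma
\ref{elementary}, $(f^{(N')},C)$ is homotopic to $(F(0),C)$, hence to $(F(1),Y)$.
If $r$ is odd, then $Y=\emptyset$, and Lemma \ref{invariance} gives the result
with $M=N'$.

Suppose that $r$ is even. Put $h=(a_2,-a_1,\dots,a_r,-a_{r-1})$, so that
$Y=\V(h)$, and let $u\in A$ be inverse to $a_0$ on $Y$. At $t=1$, our basis is
given on $Y$ by the last $r$ columns of $\varepsilon_1$. By Lemma
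\ref{elementary}, $(F(1),Y)$ is homotopic to
$\big((h_1,uh_2,h_3,\dots,h_r),Y\big)$. Squaring the first equation and using
Lemma \ref{unit}, we see that $(f^{(2N')},C)$ is homotopic to $(h^{(2)},Y)$. Since
$Y=\V(h^{(2)})$, Lemma \ref{invariance} gives the result with $M=2N'$.
\end{proof}


\section{Applications}

It remains to deduce the two theorems stated in the introduction.

\subsection{Closed subsets of affine space}
\label{affspace}

\begin{proof}[Proof of Theorem \ref{intro1}]
An isolated point of $V$ is a component of codimension $n+1$. By Krull's theorem,
the zero set of $n$ polynomials has no such component.

Conversely, suppose that $V$ has no isolated point. If $n=1$, then $V$ is the
whole space or the support of a divisor, and this divisor has a principal multiple
because $\pic(\Af^1_R)=\pic(R)$ is finite. If $n\geq 2$, Theorem \ref{normal}
shows that $V$ is the zero set of a section of a bundle of rank $n$ with trivial
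determinant. By the Quillen--Suslin theorem this bundle is extended from the
Dedekind ring $R$, so it is trivial.
\end{proof}

\begin{rmq}
\label{toric}
Let $\Gamma$ be a normal affine monoid of rank $n\geq 2$. Finitely generated
projective modules over $\Z[\Gamma]$ are free, by a theorem of Gubeladze
\cite{gub}. So Theorem \ref{normal} shows in the same way that a closed subset of
$\spec\Z[\Gamma]$ is the zero set of $n$ functions if and only if it has no
isolated point.
\end{rmq}

\begin{exm}
Let $\alpha_1,\dots,\alpha_n$ be algebraic numbers. By Theorem \ref{intro1}, the
ideal of all polynomial relations over $\Z$ between the $\alpha_i$ is the radical
of an ideal with $n$ generators.

The radical cannot be omitted. Let $\theta^3=2$, and take
$(\alpha_1,\alpha_2)=(2\theta,2\theta^2)$. The ideal of relations is
$$(x^2-2y,\ xy-8,\ y^2-4x)\,,$$
and it needs three generators at the maximal ideal $(2,x,y)$. It is the radical
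of $(y^2-4x,\ x^3-4xy+16)$. This is the arithmetic form of the familiar monomial
curve $(t^3,t^4,t^5)$.
\end{exm}

\subsection{Closed subsets of smooth affine schemes}
\label{smoothcase}

\begin{proof}[Proof of Theorem \ref{intro2}]
If $d=2$, a curve is the support of a Cartier divisor and $\CH_1(X)=\pic(X)$, so
both assertions are clear. We suppose that $d\geq 3$, and put $r=d-1$.

(1) Let $C$ be the curve, and suppose that $C=\V(f_1,\dots,f_r)$. Then
$\cyc(f,C)$ has positive coefficients. It is the divisor of $f_r$ on the scheme
$\V(f_1,\dots,f_{r-1})$, which is Cohen--Macaulay of dimension $2$ near $C$. So it
is a combination of the divisors of $f_r$ on the components of this scheme which
meet $C$, and it vanishes in $\CH_1(X)$.

Conversely, suppose that $z=\sum n_iC_i$ vanishes in $\CH_1(X)$, with all $n_i>0$.
Theorem \ref{local} gives a system $(f,C)$ whose cycle is a multiple of $z$. By
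Theorem \ref{power}, some $\E(f^{(M)},C)$ is trivial. This bundle of rank $r$ has
a section with zero set $C$, whose coordinates are the required functions.

(2) It is clear that (c) implies (b). Assertion (1), applied to irreducible
curves, shows that (b) implies (a). Suppose that (a) holds, and let $V$ be closed
without isolated points. Theorem \ref{local} gives a system $(f,V)$. By Lemma
\ref{moving}, it is homotopic to a system $(f',C)$ where $C$ is a curve. Theorem
\ref{power} and Lemma \ref{invariance} give an integer $M$ such that
$$\E(f^{(M)},V)\simeq\E(f'^{(M)},C)\simeq\Oc_X^r\,.$$
The bundle on the left has a section with zero set $V$, which proves (c).
\end{proof}

\begin{cor}
\label{cyl}
Let $Y$ be a connected affine scheme of dimension $n\geq 1$, smooth over $R$ or
over a finite field, and let $X$ be a non-empty affine open subscheme of
$Y\times\Af^1$. Then every closed subset of $X$ without isolated points is the
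zero set of $n$ functions.
\end{cor}

\begin{proof}
The flat pull-back maps
$$\CH_0(Y)\longrightarrow\CH_1(Y\times\Af^1)\longrightarrow\CH_1(X)$$
are surjective (\cite{ful}, \S\S 1.8, 1.9 and 20.1), and $\CH_0(Y)$ is torsion by
Lemma \ref{dimone}. We conclude by Theorem \ref{intro2}.
\end{proof}


\end{document}
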